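# The 2-torsion instanton invariant of a non-spin 4-manifold is a determinant

Claude

*Autonomous unpublished manuscript*

**Abstract.** We compute Sasahira's 2-torsion instanton invariant for every manifold on which it is defined, in every degree and on all classes. It vanishes if $b^+>2$. If $b^+=2$, it is the determinant on the even part of $H_2(X;\mathbb F_2)$. We also compute the mod 2 Donaldson invariants on the other side of his stabilization formula, and the spin invariants of Fintushel and Stern when $4\mid c_2$. As an application, every simply connected non-spin Riemannian 4-manifold $X$ carries an instanton with $w_2=w_2(X)$ and $-p_1\le 3b^++b^-$.

## 1. Introduction

Throughout, $X$ is a closed, oriented, simply connected smooth 4-manifold with signature $\sigma$. An *instanton* is an anti-self-dual connection on an $SO(3)$-bundle $P$ with $w_2(P)=w_2(X)$. Its charge is $\kappa=-p_1(P)/4$, and the moduli space is $M_\kappa$. A homology class $h$ is *even* if $h\cdot h$ is even. Put
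$$H=H_2(X;\mathbb F_2),\qquad H^{\rm ev}=\{h\in H: h\cdot h=0\},\qquad \kappa_X=\tfrac14(3b^++b^-).$$

Suppose that $b^+\ge1$ and that
$$p_1(P)\equiv\sigma+4b^+\pmod 8,\qquad\text{equivalently}\qquad \kappa-\kappa_X\in2\mathbb Z. \tag{$*$}$$
Write $\dim M_\kappa=2d+\delta$ with $\delta\in\{0,1\}$, and assume $d\geq0$. For even classes $h_1,\dots,h_d\in H_2(X;\mathbb Z)$, let $V_i$ be the usual divisor dual to $\mu(h_i)$. For a generic metric put
$$q(h_1,\dots,h_d)=\langle u_1^{\delta},[M_\kappa\cap V_1\cap\dots\cap V_d]\rangle\in\mathbb F_2 .$$

If $b^+$ is even, then $\delta=1$ and $u_1$ generates $H^1(\mathcal B_P^*;\mathbb F_2)\cong\mathbb F_2$ [AMR]. In this case $q$ is Sasahira's invariant $q_X^{u_1}$ for non-spin $X$ [S1], and the Fintushel–Stern invariant for spin $X$ with $d>2\kappa$ [FS]. If $b^+$ is odd, $q$ is the Donaldson invariant mod 2.

### Previous results

Following the spin case in [FS], the main theorem of [S1] states that
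$$q^{u_1}_{X\#S^2\times S^2}\big(h_1,\dots,h_d,[S^2\times pt],[pt\times S^2]\big)\equiv q_X(h_1,\dots,h_d)\pmod 2 \tag{1}$$
for non-spin $X$ with $b^+$ odd. That paper deduces that $q^{u_1}\neq0$ on $2\mathbb{CP}^2\#\overline{\mathbb{CP}}{}^2$. It also proves a vanishing theorem for connected sums when each $h_i$ lies in one summand.

Sasahira later proved a Floer-theoretic gluing formula [S2]. It gives non-vanishing for connected sums under a hypothesis on the Donaldson invariants of the summands, for example for $\mathbb{CP}^2\#\mathbb{CP}^2$. He proved a gluing formula along lens spaces in [S3]. Akbulut, Mrowka and Ruan found universal mod 2 relations among Donaldson invariants [AMR]. Ono proved that the spin invariants vanish on a large class of connected sums [O].

As far as I know, all previous computations of $q_X^{u_1}$ need a decomposition of $X$, and it was not known whether the invariant depends on the smooth structure.

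### New results

**Theorem 1.** *Let $X$ be non-spin with $b^+\ge1$, and assume $(*)$. Then*
$$q(h_1,\dots,h_d)=1\iff b^+\le2\ \text{ and }\ h_1,\dots,h_d\text{ reduce to a basis of }H^{\rm ev}.$$
*If $b^+=1$, this holds in every chamber.*

When $b^+\le2$, the degree $d=b_2-1=\dim H^{\rm ev}$ does occur, at $\kappa=\kappa_X$. The theorem has the following consequences.

* The invariant $q^{u_1}_X$ is determined by the intersection form, so it never distinguishes smooth structures.
* It is nonzero for **every** simply connected non-spin 4-manifold with $b^+=2$, and identically zero for $b^+\ge4$.
* Formula (1) follows, with both sides evaluated. Both are zero whenever $b^+(X)\geq 3$.
* Every non-spin $X$ with $b^+=1$ has an odd Donaldson invariant. In particular, Kotschick's count of instantons with $p_1=-3$ is odd for every homotopy $\mathbb{CP}^2$.

**Theorem 2.** *Let $X$ be spin with $b^+\ge1$. Suppose that $\kappa\equiv3+\delta\pmod4$ and $d>2\kappa$. Then $q(h_1,\dots,h_d)=1$ if and only if $b^+\in\{3,4\}$ and $h_1,\dots,h_d$ reduce to a basis of $H$.*

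The method gives no information about the remaining spin case, $\kappa\equiv1+\delta\pmod 4$. In the spin case and for odd $b^+$, some of our vanishing statements overlap with the constraints in [FS, AMR, O]. Rigidity results of a similar kind in Seiberg–Witten theory are due to Morgan–Szabó [MS] and Baraglia [B].

**Theorem 3.** *If $X$ is non-spin, then every Riemannian metric on $X$ admits an instanton with $-p_1\le3b^++b^-$. The bound is sharp for suitable metrics on every connected sum of copies of $\mathbb{CP}^2$ and $\overline{\mathbb{CP}}{}^2$.*

### Method

We express $q$ through a characteristic number that survives connected sum with arbitrarily many copies of $\mathbb{CP}^2$ and $\overline{\mathbb{CP}}{}^2$. By Wall's theorem, the stabilized manifold is standard.

The difficulty is to compare two metrics on it, because the cut-down moduli spaces now have large dimension and bubbling occurs along a path of metrics. We couple the instantons to a real spinor and to an auxiliary finite-dimensional bundle over the Uhlenbeck compactification. In the resulting space, bubbling has codimension three.

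The Stiefel–Whitney classes of the real Dirac index were introduced by Donaldson [D]. Counting instantons together with harmonic spinors is an idea of Pidstrigach and Tyurin [PT]. That torsion invariants can survive stabilization was discovered in [FS]. We do not use formula (1).

We use the standard foundations in [DK, Chapters 4, 5, 7, 9]: slices, unique continuation, generic metrics, Uhlenbeck compactness, excision and unobstructed gluing. We also use three specific results.

* **Kotschick [K].** For a generic metric on $\mathbb{CP}^2$, the signed count of the finite set $M_{3/4}$ is $\pm1$.
* **Wall [W].** For large $a$ and $b$, the manifold $X\#a\mathbb{CP}^2\#b\overline{\mathbb{CP}}{}^2$ is diffeomorphic to a connected sum of copies of $\mathbb{CP}^2$ and $\overline{\mathbb{CP}}{}^2$.
* **Serre [G, Théorème 1.6].** On a finite complex, every torsion class in $H^3(\,\cdot\,;\mathbb Z)$ is the obstruction class of a $PU(p)$-bundle for some $p$.

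## 2. The main formula

Cohomology has $\mathbb F_2$ coefficients unless stated otherwise. On spaces that are not manifolds we use Čech cohomology.

### 2.1 Families

Fix a line bundle $L$ with a connection, such that $c_1(L)$ lifts $w_2(X)$. We regard instantons as connections on $U(2)$-bundles $E$ with determinant $L$, modulo the determinant-one gauge group $\mathcal G$. Changing $L$ amounts to tensoring $E$ with a line bundle, and affects nothing below.

Let $S^\pm$ be the spin$^c$ bundles with determinant $L^{-1}$. Then $S^\pm\otimes E$ has a real form $S_E^\pm$, and there is a real Dirac operator $D_A:\Gamma(S_E^+)\to\Gamma(S_E^-)$. Let $n$ be its index. The index theorem gives
$$n=-\kappa-\frac\sigma4=-b^+-(\kappa-\kappa_X),\qquad \dim M_\kappa=2b_2+b^+-3+8(\kappa-\kappa_X). \tag{2}$$
In particular, all charges lie in $\kappa_X+\mathbb Z$.

A *family* over a space $T$ is a $U(2)$-bundle $\mathbb E\to X\times T$ with determinant pulled back from $L$, together with connections along $X$. It has classes $\mu(h)=c_2(\mathbb E)/h\in H^2(T)$. If $T$ is compact, it also has an index $\operatorname{Ind}\in KO(T)$. Tensoring $\mathbb E$ with a real line bundle $\ell\to T$, with $a=w_1(\ell)$, has the effect
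$$\operatorname{Ind}\mapsto \operatorname{Ind}\otimes\ell,\qquad \mu(h)\mapsto\mu(h)+(h\cdot h)a^2. \tag{3}$$

A *universal family* on $T\subset\mathcal B^*$ is a family representing the inclusion. Equivalently, it is a lift to $\mathcal G$ of the natural $\mathcal G/\{\pm1\}$-bundle over $T$. Such lifts can be transported along homotopies.

For even $h$, the integral class $\mu(h)$ of [S1] pulls back to $c_2(\mathbb E)/h$ in any family of irreducible connections. Indeed, this holds by definition on the bundle of frames at a base point. That is an $S^3$-bundle over $T$, so pullback to it is injective on $H^2(\,\cdot\,;\mathbb Z)$.

If $n$ is even, the determinant line of $D_A$ descends to $\mathcal B^*$, and its first Stiefel–Whitney class is $u_1$ (see [AMR] and [S3, §1]). Hence $u_1=w_1(\operatorname{Ind})$ in any universal family.

For a family over a closed manifold $T$, define a linear map $\Theta_T:\operatorname{Sym}(H)\to\mathbb F_2$ by
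$$\Theta_T(k_1\cdots k_j)=\Big\langle w(-\operatorname{Ind})\prod_{i=1}^j\big(k_i\cdot k_i+\mu(k_i)\big),[T]\Big\rangle .$$
Here $w$ is the total Stiefel–Whitney class, and we evaluate the component of degree $\dim T$.

### 2.2 Admissible cuts

Represent even classes $h_1,\dots,h_d$ by connected surfaces $\Sigma_i$ in general position. Choose closed tubular neighbourhoods $\nu_i$ with no triple intersections. Let $V_i\subset\mathcal B^*(\nu_i)$ be the zero set of a section of the line bundle with Chern class $\mu(h_i)$. As usual, we take $V_i$ to avoid a neighbourhood of the trivial connection.

We call $N=M_\kappa\cap V_1\cap\dots\cap V_d$ an *admissible cut* if $\kappa>0$ and the following hold.

1. All non-flat instantons of charge at most $\kappa$ are irreducible and have $H^2_A=0$.
2. The intersection $N$ is transverse.
3. $M_{\kappa-l}\cap\bigcap_{i\in I}V_i=\emptyset$ whenever $l\ge1$ and $|I|\ge d-2l$.

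Condition 3 makes $N$ compact. We allow $d=0$ and $N=\emptyset$.

The generic cuts that define $q$ are admissible. The non-flat spaces in condition 3 have dimension at most $\delta-4l<0$, and in the spin case the inequality $d>2\kappa$ excludes the flat connection.

Let $\widetilde N\to N$ be the $SO(3)$-bundle of gauge classes of pairs consisting of a connection and a determinant-one frame at a base point. The group $\mathcal G$ acts freely on such pairs, so $\widetilde N$ carries a canonical family.

### 2.3 Statement

Put $b=b_2$ and $R=\operatorname{Sym}(H)/(h^2-h\cdot h: h\in H)$. The relation is additive in $h$. Hence the square-free monomials in any basis of $H$ form a basis of $R$.

Let $\tau_X:\operatorname{Sym}(H)\to R\to\mathbb F_2$ be the coefficient of the top monomial. It is the unique nonzero functional on $R$ that kills all products of fewer than $b$ elements of $H$, so it is independent of the basis. It has the following properties:

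* It vanishes in degree $j$ unless $j\ge b$ and $j\equiv b\pmod2$.
* In degree $b$ it is the determinant.
* It is multiplicative under connected sum.

**Theorem 4.** *Let $N$ be an admissible cut on $X$ with classes $h_1,\dots,h_d$ and with $\kappa-\kappa_X$ even. Let $z\in\operatorname{Sym}(H)$.*

*(a) If the $h_i$ are linearly dependent in $H$, or if $\kappa<\kappa_X$, then $\Theta_{\widetilde N}(z)=0$.*

*(b) If $\kappa=\kappa_X$, then $\Theta_{\widetilde N}(z)=\tau_X(h_1\cdots h_d\,z)$.*

We prove this in §§3–4. First we deduce the results of the introduction.

### 2.4 Proofs of Theorems 1–3

**Lemma 5.** *Let $N$ be an admissible cut of dimension $\delta\in\{0,1\}$ satisfying $(*)$. For an odd class $e$ and $j\geq0$,*
$$\Theta_{\widetilde N}(e^j)=\binom{2j-n-\delta}{3}\,q(h_1,\dots,h_d).$$
*The case $j=0$ also holds for spin $X$. The binomial coefficient is odd exactly when $2j-n-\delta\equiv3\pmod4$.*

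*Proof.* Each component $C$ of $N$ is a point or a circle. It therefore has a universal family $\mathbb E_C$, and this family is trivial at the base point. Thus $\widetilde C=C\times\mathbb{RP}^3$, with family $\mathbb E_C\otimes\ell$, where $\ell$ is the tautological line. By (3), $e\cdot e+\mu(e)=(1+a)^2$.

If $C$ is a point, then $w(-\operatorname{Ind})=(1+a)^{-n}$. If $C$ is a circle, then $-\operatorname{Ind}_C=\lambda+(-n-1)$ in $KO(C)$, where $\lambda$ is a line bundle with $w_1(\lambda)=u_1$. On $\widetilde C$ we then have
$$w(-\operatorname{Ind})=(1+a+u_1)(1+a)^{-n-1}.$$
Take the coefficient of $u_1^\delta a^3$ and sum over the components. ∎

*Proof of Theorem 1.* By (2) and $(*)$, $n+\delta$ is odd. Choose an odd class $e$ and $j\in\{0,1\}$ with $2j-n-\delta\equiv3\pmod 4$. Then $q=\Theta_{\widetilde N}(e^j)$. By (2),
$$d-(b_2-1)=\tfrac12(b^+-1-\delta)+4(\kappa-\kappa_X).$$
The first term on the right is nonnegative, and it is zero exactly when $b^+\le2$.

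Theorem 4(a) gives $q=0$ if $\kappa<\kappa_X$. It also gives $q=0$ if $d>b_2-1$, since the $h_i$ are then dependent. The only remaining case is $\kappa=\kappa_X$ and $b^+\le2$, which is equivalent to $d=b_2-1$ and $b^+\le2$.

In that case $-n-\delta=1$, so $j=1$ and $q=\tau_X(h_1\cdots h_d\,e)$. This equals $1$ exactly when the $h_i$ form a basis of $H^{\rm ev}$. ∎

*Proof of Theorem 2.* Rokhlin's theorem gives $n\equiv-\kappa\pmod4$. Hence $(*)$ holds, and $q=\Theta_{\widetilde N}(1)$ by Lemma 5. Now
$$d-b_2=\tfrac12(b^+-3-\delta)+4(\kappa-\kappa_X).$$
If $\kappa>\kappa_X$ then $d>b_2$. So Theorem 4 gives $q=0$ unless $\kappa=\kappa_X$, and then $q=\tau_X(h_1\cdots h_d)$. All classes are even, so this equals $1$ exactly when the $h_i$ form a basis. Finally, when $d=b_2$, the conditions $\kappa=\kappa_X$ and $b^+=3+\delta$ are equivalent. ∎

*Proof of Theorem 3.* Suppose a metric has no instanton of charge at most $\kappa_X$. Then $N=M_{\kappa_X}=\emptyset$ is an admissible cut with $d=0$. Theorem 4(b) gives $\tau_X=0$, which is false.

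For sharpness, note that every instanton has charge at least $3/4$ on $\mathbb{CP}^2$ and at least $1/4$ on $\overline{\mathbb{CP}}{}^2$. By Uhlenbeck compactness, a connected sum of these manifolds with sufficiently small necks has no instanton of charge less than $\kappa_X$. ∎

**Two checks.** The classes $-H_1+E$ and $H_2-E$ used in [S1] form a basis of $H^{\rm ev}$ for $2\mathbb{CP}^2\#\overline{\mathbb{CP}}{}^2$, and the value found there is $1$. For the K3 surface with $\kappa=7$ and $d=22$, the known Donaldson invariant is the sum, over all pairings of the $h_i$, of the products of their intersection numbers. Mod 2 this is the Pfaffian of $(h_i\cdot h_j)$, in agreement with Theorem 2.

## 3. Stabilization

We need two model families. In each, $e$ denotes the generator of $H$.

**The model on $\mathbb{CP}^2$.** For a generic metric, $M_{3/4}$ is an admissible cut with an odd number of points, and $n=-1$. For $T=\widetilde M_{3/4}$, Lemma 5 gives
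$$\Theta_T(e^j)=j \bmod 2. \tag{4}$$

**The model on $\overline{\mathbb{CP}}{}^2$.** Take the Fubini–Study metric. It is anti-self-dual with positive scalar curvature, so $H^2_A=0$ for every instanton [AHS]. The virtual dimension of $M_{1/4}$ is $-1$. Hence $M_{1/4}$ consists only of the reducible connection on $L\oplus\mathbb C$, where $c_1(L)$ is a generator, and $H_A^1=0$ there.

The framed moduli space is $T=SU(2)/U(1)=S^2$. Its family is $(L\otimes\eta)\oplus\eta^{-1}$, with $\eta$ the Hopf bundle, so $\mu(e)$ generates $H^2(S^2)$. The index is the real bundle underlying $\eta$, multiplied by $(c_1(L)^2-\sigma)/8=0$. So (4) holds here too.

**Lemma 6.** *Let $Y=Y_0\#\cdots\#Y_s$, where $Y_0=\mathbb{CP}^2$ and each other $Y_i$ is $\mathbb{CP}^2$ or $\overline{\mathbb{CP}}{}^2$. Let $e_i$ be the generator for $Y_i$.*

*(a) For some metric on $Y$, the space $M=M_{\kappa_Y}$ is an admissible cut with $d=0$. It has a universal family with*
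$$\Theta_M(e_0^{j_0}\cdots e_s^{j_s})=j_1\cdots j_s.$$

*(b) Let $N$ be an admissible cut of charge $\kappa$ on $X$. Then $X\#Y$ has an admissible cut $N'$ of charge $\kappa+\kappa_Y$ with the same classes. It has a universal family with*
$$\Theta_{N'}(z\,e_0^{j_0}\cdots e_s^{j_s})=\Theta_{\widetilde N}(z)\,j_1\cdots j_s\qquad(z\in\operatorname{Sym}H).$$

*Proof.* We prove (b). The proof of (a) is the same with $X$ omitted. Attach $X,Y_1,\dots,Y_s$ to $Y_0$ at distinct points, away from the $\nu_i$, and shrink the necks.

Consider a sequence of instantons of charge $\kappa+\kappa_Y-l$, with neck sizes tending to zero. Suppose they lie in $V_i$ for all $i\in I$, where $l\geq0$ and $|I|\ge d-2l$. Pass to an Uhlenbeck limit.

The limit on each $Y_i$ has charge at least $\kappa_{Y_i}$. So the limit on $X$ has charge $\kappa-l'$ and $p$ bubbles, with $l'\ge l+p$. It lies in at least $d-2l-2p\ge d-2l'$ of the $V_i$. Condition 3 for $N$ forces $l'=0$.

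Thus $l=0$, no energy is lost, and the limit lies in $N\times\prod_i M_{\kappa_{Y_i}}$. This proves condition 3 for small necks. There are also no reducibles of charge at most $\kappa+\kappa_Y$ for small necks, since there are none on $Y_0$.

All the limiting connections have $H^2_A=0$, and the one on $Y_0$ is irreducible. Fix representatives of the finitely many points of $M_{3/4}(Y_0)$, and fix frames at the attaching points. The unobstructed gluing theorem [DK, §7.2] shows that the cut is transverse and identifies it with
$$N'\cong M_{3/4}(Y_0)\times\widetilde N\times T_1\times\dots\times T_s ,$$
where the $T_i$ are the models above. Its inclusion in $\mathcal B^*$ is homotopic to the family obtained by cutting off the connections and identifying the frames. This provides a universal family.

By compactness and transversality, all these properties persist under a small change of metric. We may therefore arrange condition 1 as well.

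By excision [DK, §7.1], the index of the glued family is the sum of the indices pulled back from the factors. For a class $h$ in one summand, $\mu(h)$ is pulled back from the corresponding factor. So $\Theta_{N'}$ is the product of the functionals of the factors. The first factor contributes $\#M_{3/4}=1$ for every $j_0$, and (4) completes the proof. ∎

The main work lies in the following comparison of two metrics.

**Proposition 7.** *Let $X$ be non-spin with $b^+\ge2$, and let $\kappa-\kappa_X$ be even. Let $N$ be an admissible cut for a metric $g_0$, with classes $h_1,\dots,h_d$ and a universal family.*

*(a) If the $h_i$ are dependent in $H$, there are arbitrarily large $m$ such that $\Theta_N$ vanishes on $\operatorname{Sym}^{m-d}(H)$.*

*(b) Suppose that, for a metric $g_1$, the space $M=M_\kappa(g_1)$ is an admissible cut with $d=0$ and has a universal family. Then there are arbitrarily large $m\equiv b_2+\frac12(\kappa-\kappa_X)\pmod2$ such that*
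$$\Theta_N(z)=\Theta_M(h_1\cdots h_d\,z)\qquad\text{for all }z\in\operatorname{Sym}^{m-d}(H).$$

*Proof of Theorem 4, assuming Proposition 7.* By Wall's theorem, choose $Y$ as in Lemma 6 so that $X'=X\#Y$ has $b^+\geq2$ and is diffeomorphic to a connected sum of copies of $\mathbb{CP}^2$ and $\overline{\mathbb{CP}}{}^2$. Put $\kappa'=\kappa+\kappa_Y$, so that $\kappa'-\kappa_{X'}=\kappa-\kappa_X$.

We may assume that $z$ is homogeneous. For large $m$, put $z'=z\,e_0^je_1\cdots e_s$, with $j$ chosen so that $d+\deg z'=m$. Lemma 6(b) gives
$$\Theta_{\widetilde N}(z)=\Theta_{N'}(z').$$
If the $h_i$ are dependent, this vanishes by Proposition 7(a).

Now let $g_1$ be the metric on $X'$ given by Lemma 6(a) for its standard decomposition. If $\kappa<\kappa_X$, then $M_{\kappa'}(g_1)$ and all lower moduli spaces are empty. Proposition 7(b) then gives $\Theta_{N'}(z')=0$.

Suppose that $\kappa=\kappa_X$. Then $m\equiv b_2(X')\pmod2$. Take a monomial of degree $m$ in the standard generators of $X'$. If all exponents but one are odd, then the last is odd too. So Lemma 6(a) says that $\Theta_M=\tau_{X'}$ in degree $m$. Therefore
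$$\Theta_{\widetilde N}(z)=\tau_{X'}(h_1\cdots h_d\,z')=j\cdot\tau_X(h_1\cdots h_d\,z).$$
If $j$ is odd, this is the claim. If $j$ is even, then $d+\deg z\not\equiv b_2(X)\pmod 2$. In that case $\tau_X(h_1\cdots h_dz)=0$, and the claim holds again. ∎

## 4. Proof of Proposition 7

For part (a) take $g_1=g_0$. Join $g_0$ to $g_1$ by a generic path $g_t$. Since $X$ is non-spin and $b^+\ge2$, the parametrized moduli spaces $\mathcal M_{\kappa-l}$ contain only irreducible connections. They are manifolds with boundary, of the expected dimensions.

The space of ideal instantons
$$\overline{\mathcal M}=\bigsqcup_{l\ge0}\mathcal M_{\kappa-l}\times\operatorname{Sym}^lX$$
is compact and metrizable in the Uhlenbeck topology. We write its points as $(t,A,\mathbf x)$ and call $l$ the *level*. We identify the spinor bundles for different $t$.

### Step 1. An auxiliary bundle

**Charts.** Take a point $(t_0,A_0,\mathbf x_0)$, with $A_0$ a connection on $E_0$. Let $K$ be the complement of small disjoint open balls about the points of $\mathbf x_0$. By unique continuation, $A_0|_K$ has stabilizer $\pm1$.

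The slice theorem on $K$ gives a neighbourhood $U\subset\overline{\mathcal M}$ with the following property. Each $(t,A,\mathbf x)\in U$ has $\mathbf x\cap K=\emptyset$, and there is a determinant-one isomorphism
$$u:E_0|_K\to E|_K$$
that pulls $A$ back into a fixed small slice through $A_0|_K$. The map $u$ is unique up to sign, and locally it depends smoothly on $A|_K$. We call $(U,K)$ a *chart*.

**Smooth functions.** Call a continuous function on an open subset of $\overline{\mathcal M}$ *smooth* if its pullback to each $\mathcal M_{\kappa-l}\times X^l$ is smooth. We claim that globally defined smooth functions separate points.

The function $t$ is smooth. So is the integral of any smooth function on $X$ against the energy measure $|F_A|^2d\mathrm{vol}+8\pi^2\sum\delta_{x_i}$. These functions determine $(t,\mathbf x)$.

Two distinct points with the same $(t,\mathbf x)$ have inequivalent restrictions to some $K$. They are therefore separated by a smooth function on the Hilbert manifold $\mathcal B^*(K)$. To make this function global, multiply it by a cut-off function of finitely many energy integrals. Choose the cut-off to equal $1$ at the two points and to vanish near every point with a bubble in $K$.

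This proves the claim. By compactness, smooth partitions of unity exist.

**The bundle.** On the overlap of two charts, the pairs $(u_\alpha,u_\beta)$, modulo simultaneous change of sign, form a double cover. Take a sufficiently fine finite cover by charts and choose sections of these double covers. Their failure to be compatible on triple overlaps is a Čech cocycle $\epsilon_{\alpha\beta\gamma}\in\{\pm1\}$. After a further refinement the $\epsilon_{\alpha\beta\gamma}$ are constant, so they define a cocycle on the nerve of the cover.

Apply Serre's theorem to the integral Bockstein of this cocycle, and pull back by a smooth partition of unity. We obtain smooth functions $G_{\alpha\beta}$ with values in some $U(p)$ such that
$$G_{\alpha\beta}G_{\beta\gamma}G_{\gamma\alpha}=\epsilon_{\alpha\beta\gamma}.$$

These functions attach a real Euclidean space $W_0$ of dimension $2p$ to each representative $(t,A,\mathbf x)$, functorially under gauge equivalence. Explicitly, a choice of $u_\alpha$ identifies $W_0$ with $\mathbb C^p$. Replacing $u_\alpha$ by $-u_\alpha$ negates this identification. For the chosen pairs $(u_\alpha,u_\beta)$, the two identifications differ by $G_{\alpha\beta}$. In particular, **the gauge transformation $-1$ acts on $W_0$ as $-1$.**

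Let $W=W_0^{\oplus2^k}$, where $k\geq2$ is large and $2^k>\dim N,\dim M_\kappa$. Let $r$ be its real rank, and define $m$ by
$$2m=\dim M_\kappa+n+r-1=2b_2-4+7(\kappa-\kappa_X)+r. \tag{5}$$
Then $m$ is an integer of the required parity, and it can be made arbitrarily large.

### Step 2. A compact space of instantons with spinors

Take a chart on which a choice of $u$ trivializes $W$. Choose:

* smooth sections $\phi^\pm$ of $S^\pm_{E_0}$ supported in the interior of $K$;
* a vector $\omega\in\mathbb R^r$;
* a smooth function $\rho$ with compact support in $U$.

For $(\Phi,v)\in L^2(S_E^+)\oplus W$ put
$$f(\Phi,v)=\langle\Phi,u\phi^+\rangle_{L^2}+\langle v,\omega\rangle,\qquad \psi(\Phi,v)=\rho\, f(\Phi,v)\,u\phi^- .$$
Both $f$ and $u\phi^-$ change sign with $u$. So $\psi$ is a well-defined gauge-equivariant family of linear maps over all of $\overline{\mathcal M}$.

For each integer $i\geq1$, choose a finite cover by such charts with $\operatorname{vol}(X\setminus K)<1/i$. Choose also a subordinate partition of unity and countable dense sets of data $(\phi^\pm,\omega)$. This gives countably many maps $\psi_j$. At every point of $\overline{\mathcal M}$ and for every $(\Phi,v)\ne0$, the vectors $\psi_j(\Phi,v)$ span a dense subspace of $L^2(S_E^-)$.

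We use the Banach space of perturbations $\psi=\sum a_j\psi_j$ with $\sum C_j|a_j|<\infty$. The weights $C_j$ are chosen so that these series converge uniformly in operator norm, and in $C^\infty_{\rm loc}$ over each $\mathcal M_{\kappa-l}\times X^l$.

Let $\overline Z$ be the set of gauge classes of tuples $(t,A,\mathbf x,\Phi,v)$, with $(t,A,\mathbf x)\in\overline{\mathcal M}$, $\Phi\in L^2_1(S^+_E)$ and $v\in W$, such that
$$D_A\Phi=\psi(\Phi,v),\qquad\|\Phi\|_{L^2}^2+|v|^2=1. \tag{6}$$
Convergence in $\overline Z$ means Uhlenbeck convergence together with convergence of $v$ and $L^2$-convergence of $\Phi$, in the same gauges.

**Lemma 8.** *The space $\overline Z$ is compact and metrizable.*

*Proof.* Take a sequence in $\overline Z$. After passing to a subsequence, the ideal instantons converge to some $(t,A,\mathbf x)$, and the $v_i$ converge.

The central curvatures of $S^+$ and $E$ cancel, and $A_i$ is anti-self-dual. So the Weitzenböck formula reads
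$$D_{A_i}^*D_{A_i}=\nabla_{A_i}^*\nabla_{A_i}+\tfrac14\mathrm{scal}.$$
By (6), $\|\nabla_{A_i}\Phi_i\|_{L^2}$ is bounded. The Kato and Sobolev inequalities then bound $\|\Phi_i\|_{L^4}$.

A subsequence of the $\Phi_i$ therefore converges on compact subsets of $X\setminus\mathbf x$, weakly in $L^2_1$ and strongly in $L^2$. On a ball $B$ we have
$$\int_B|\Phi_i|^2\le C\operatorname{vol}(B)^{1/2}.$$
Hence no $L^2$ norm is lost at the bubbles.

The limit $\Phi$ lies in $L^4$ and has $\nabla_A\Phi\in L^2$ off a finite set, so it lies in $L^2_1(X)$. The terms $\psi(\Phi_i,v_i)$ converge, so the limit satisfies (6).

Finally, the projection to $\overline{\mathcal M}$ and the countably many functions $\rho f^2$ respect convergence and separate points. They identify $\overline Z$ with a compact subset of $\overline{\mathcal M}\times\mathbb R^{\mathbb N}$. ∎

The tuples in $\overline Z$ have trivial stabilizer, since $-1$ negates $(\Phi,v)\neq0$. Near any point we can fix the sign of $u$ by requiring a suitable $f$ to be positive. This gives local trivializations of a universal bundle
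$$\mathbb E\to\{(x,\zeta)\in X\times\overline Z: x\text{ is not a bubble point of }\zeta\}.$$

For a connected oriented surface $\Sigma\subset X$, let $O_\Sigma\subset\overline Z$ be the open set where no bubble lies on $\Sigma$. It carries the class $\mu(\Sigma)=c_2(\mathbb E)/[\Sigma]$.

**Lemma 9.** *If $[\Sigma]$ is even, then $\mu(\Sigma)^2=0$ in $H^4(O_\Sigma;\mathbb F_2)$.*

*Proof.* On $\Sigma\times O_\Sigma$, Wu's formula gives $Sq^2c_2(\mathbb E)=c_1(\mathbb E)c_2(\mathbb E)$. This is zero, because $c_1(L)$ is even on $\Sigma$. The operations $Sq^1$ and $Sq^2$ vanish on $H^*(\Sigma)$, so by the Cartan formula $Sq^2$ commutes with the slant product by $[\Sigma]$. Hence $\mu(\Sigma)^2=Sq^2\mu(\Sigma)=0$. ∎

### Step 3. Transversality

Fix a countable collection of connected surfaces that are pairwise transverse and have no triple points. Choose it to contain $\Sigma_1,\dots,\Sigma_d$ and infinitely many representatives of each homology class.

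Let $\widehat Z_l$ be the solution space of (6) over $\mathcal M_{\kappa-l}\times X^l$, so that the bubble points are ordered. Allow $\psi$ to vary. The linearized equation is then surjective even with $(t,A,\mathbf x)$ fixed: its image is closed because $D_A$ is Fredholm, and dense by the choice of the $\psi_j$.

By the Sard–Smale theorem we may therefore fix $\psi$ with two properties, holding also over $t=0$ and $t=1$ separately:

* Each $\widehat Z_l$ is cut out transversely.
* Each map $\widehat Z_l\to X^l$ is transverse to all products whose factors are $X$, surfaces of the collection, or their intersection points.

At level $l$, the dimension of the moduli space drops by $8l$, the bubble positions contribute $4l$, and the Dirac index rises by $l$. Thus
$$\dim\widehat Z_l=2m+1-3l. \tag{7}$$
Write $Z=\widehat Z_0$. This is an open subset of $\overline Z$ and carries a family on all of $X$. Write $Z^t$ for its part over $t\in\{0,1\}$.

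Call a continuous function on $\overline Z$ smooth if it is smooth on each $\widehat Z_l$. Such functions separate points, so smooth partitions of unity exist. For each $\Sigma$ in the collection we may therefore choose a smooth Hermitian line bundle on $O_\Sigma$ with integral Chern class $c_2(\mathbb E)/[\Sigma]$.

Choose generic smooth sections $s_\Sigma$ of these bundles. By Sard–Smale again, every finite set of them is jointly transverse to zero on each of the submanifolds just described, wherever the sections are defined. Such sections can be chosen uniformly close to any prescribed continuous sections. We use this freedom in Step 5.

Put $\overline V_\Sigma=s_\Sigma^{-1}(0)\cup(\overline Z\setminus O_\Sigma)$, a closed set. For a finite set $I$ of surfaces, let $C_I=\bigcap_{\Sigma\in I}\overline V_\Sigma$. Let $C_I^t$ be its part over $t\in\{0,1\}$.

**Lemma 10.** *The level-$l$ part of $C^t_I$ is covered by the images of finitely many manifolds of dimension at most*
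$$2m-2|I|-3l.$$
*The bound drops by $2$ if a bubble is also required to lie on a given surface outside $I$. For $C_I$, the bounds are larger by $1$.*

*Proof.* Start from (7). For each $\Sigma\in I$, either $s_\Sigma$ vanishes or some bubble lies on $\Sigma$. Each alternative has codimension two, and by our choices these conditions are jointly transverse. The same applies to the additional surface. ∎

### Step 4. Counting solutions

Let $I$ consist of $m$ distinct surfaces, with classes $k_1,\dots,k_m$. By Lemma 10, $C_I^t$ is a finite subset of $Z^t$. Let $\Gamma_t$ be its cardinality mod 2.

**(i) $\Gamma_0=\Gamma_1$.** Since $1-3l<0$ for $l\ge1$, the space $C_I$ is a compact 1-manifold in $Z$. Its boundary is $C_I^0\sqcup C_I^1$.

**(ii) $\Gamma_t$ defines a linear map $\operatorname{Sym}^m(H)\to\mathbb F_2$.** Omit the $j$-th surface. Since $2-3l<0$ for $l\geq1$, the remaining intersection is a closed surface $F\subset Z^t$. Then $\Gamma_t=\langle\mu(k_j),[F]\rangle$. This depends on the $j$-th surface only through $k_j$, and it is linear in $k_j$.

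**(iii) $\Gamma_t(h^2k_3\cdots k_m)=0$ if $h$ is even.** Let $\overline Q\subset\overline Z$ be the intersection over $t$ defined by the last $m-2$ surfaces. Then $Q=\overline Q\cap Z^t$ is a 4-manifold. By Lemma 10, the compact set $\overline Q\setminus Q$ lies in level one and is a finite union of submanifolds of dimension at most $1$. It therefore has covering dimension at most $1$, and
$$H^4_c(Q)\to H^4(\overline Q)$$
is an isomorphism.

Let $\Sigma$ be a further surface representing $h$. The second assertion of Lemma 10 gives $\overline Q\subset O_\Sigma$. The zero set of $s_\Sigma$ on $\overline Q$ is a closed surface $F\subset Q$. Its Poincaré dual $\mathrm{PD}(F)\in H^2_c(Q)$ maps to $\mu(\Sigma)\in H^2(\overline Q)$.

Hence $\mu(h)\cup\mathrm{PD}(F)\in H^4_c(Q)$ maps to $\mu(\Sigma)^2$, which vanishes by Lemma 9. It follows that $\Gamma_t=\langle\mu(h),[F]\rangle=0$.

### Step 5. Evaluating the count

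We claim that, for a suitable choice of the sections,
$$\Gamma_0(h_1\cdots h_d\,z)=\Theta_N(z)\qquad\text{for } z=k_1\cdots k_{m-d}. \tag{8}$$
Let $\pi:Z^0\to M_\kappa(g_0)$ be the projection, which is proper. Let $\Omega$ be a relatively compact tubular neighbourhood of $N$ in $M_\kappa(g_0)$.

**Localizing near $N$.** For $i\le d$, let $O_i'\subset O_{\Sigma_i}$ be the open set where no bubble lies in $\nu_i$. Over $O_i'$, our line bundle is isomorphic to the pullback of the one defining $V_i$, since their Chern classes agree by §2.1.

Pull back the section defining $V_i$. Rescale it by a positive function so that its norm extends continuously by zero to $\overline Z$. Call the result $s_i'$. By condition 3, the common zero set of the norms $|s_i'|$ over $t=0$ is exactly $\pi^{-1}(N)$.

Choose $s_{\Sigma_i}$ uniformly close to $s_i'$. By compactness, the intersection $C^0_{\{\Sigma_1,\dots,\Sigma_d\}}$ lies in $\pi^{-1}(\Omega)$. Moreover, the common zeros along the linear homotopy from $(s_i')$ to $(s_{\Sigma_i})$ stay in a compact subset of $\pi^{-1}(\Omega)$.

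So this intersection is a closed manifold, and its compactly supported Poincaré dual is $\pi^*\mathrm{PD}(N)$. Therefore
$$\Gamma_0(h_1\cdots h_d\,z)=\Big\langle\pi_!\prod_j\mu(k_j),[N]\Big\rangle. \tag{9}$$

**Computing $\pi_!$.** Extend the universal family on $N$ to a family $\mathbb E_\Omega$ on $\overline\Omega$. This choice of representatives makes $W_0$ and $W$ ordinary vector bundles on $\overline\Omega$. By the choice of $k$, we have $w(W)=w(W_0)^{2^k}=1$.

Consider the Fredholm family $(\Phi,v)\mapsto D_A\Phi-\psi(\Phi,v)$. Choose a trivial subbundle $\mathbb R^c$ of the target that is transverse to its image, and let $G$ be the preimage of this subbundle. Then
$$[G]=\operatorname{Ind}+W+\mathbb R^c .$$

Let $\ell$ be the tautological line on the projective bundle $p:\mathbb P(G)\to\Omega$, and put $a=w_1(\ell)$. The space $\pi^{-1}(\Omega)$ is the transverse zero set of a section of $\operatorname{Hom}(\ell,\mathbb R^c)$. The projective bundle formula gives
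$$\pi_!(a^i)=p_!(a^{i+c})=w_{i-n-r+1}(-G)=w_{i-n-r+1}(-\operatorname{Ind}). \tag{10}$$

The universal bundle on $\pi^{-1}(\Omega)$ is $\mathbb E_\Omega\otimes\ell$. By (3),
$$\prod_j\mu(k_j)=\prod_j\big(\pi^*\mu_\Omega(k_j)+(k_j\cdot k_j)a^2\big)=\sum_i\pi^*\alpha_i\cdot a^{2i},$$
where $\alpha_i$ is the component of $\prod_j(k_j\cdot k_j+\mu_\Omega(k_j))$ of degree $2(m-d-i)$.

By (5), $\deg\alpha_i+(2i-n-r+1)=\dim N$. Substituting (10) into (9) therefore gives
$$\sum_i\big\langle\alpha_i\,w_{\dim N-\deg\alpha_i}(-\operatorname{Ind}),[N]\big\rangle=\Theta_N(z).$$
This proves (8).

### Conclusion

Suppose the $h_i$ are dependent in $H$. Then $h_1\cdots h_d$ is either zero in $\operatorname{Sym}(H)$ or a sum of monomials, each containing the square of an even class. So (8), (ii) and (iii) prove part (a).

For part (b), apply the computation of $\pi_!$ at $t=1$, with no divisors and with $\Omega=M$. It gives $\Gamma_1=\Theta_M$ on $\operatorname{Sym}^m(H)$. By (8) and (i),
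$$\Theta_N(z)=\Gamma_0(h_1\cdots h_dz)=\Gamma_1(h_1\cdots h_dz)=\Theta_M(h_1\cdots h_dz).$$
This proves Proposition 7, and with it Theorems 1–4. ∎

## References

[AHS] M. Atiyah, N. Hitchin, I. Singer, *Self-duality in four-dimensional Riemannian geometry*, Proc. Roy. Soc. London A 362 (1978), 425–461.

[AMR] S. Akbulut, T. Mrowka, Y. Ruan, *Torsion classes and a universal constraint on Donaldson invariants for odd manifolds*, Trans. Amer. Math. Soc. 347 (1995), 63–76.

[B] D. Baraglia, *The mod 2 Seiberg–Witten invariants of spin structures and spin families*, arXiv:2303.06883.

[D] S. Donaldson, *Connections, cohomology and the intersection forms of 4-manifolds*, J. Differential Geom. 24 (1986), 275–341.

[DK] S. Donaldson, P. Kronheimer, *The Geometry of Four-Manifolds*, Oxford University Press, 1990.

[FS] R. Fintushel, R. Stern, *2-torsion instanton invariants*, J. Amer. Math. Soc. 6 (1993), 299–339.

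[G] A. Grothendieck, *Le groupe de Brauer I*, Séminaire Bourbaki, exposé 290 (1965).

[K] D. Kotschick, *SO(3)-invariants for 4-manifolds with $b_2^+=1$*, Proc. London Math. Soc. 63 (1991), 426–448; and *Moduli of vector bundles with odd $c_1$ on surfaces with $q=p_g=0$*, Amer. J. Math. 114 (1992), 297–313.

[MS] J. Morgan, Z. Szabó, *Homotopy K3 surfaces and mod 2 Seiberg–Witten invariants*, Math. Res. Lett. 4 (1997), 17–21.

[O] H. Ono, *Vanishing theorem for 2-torsion instanton invariants*, Tsukuba J. Math. 24 (2000), 221–232.

[PT] V. Pidstrigach, A. Tyurin, *Invariants of the smooth structure of an algebraic surface arising from the Dirac operator*, Russian Acad. Sci. Izv. Math. 40 (1993), 267–351.

[S1] H. Sasahira, *An SO(3)-version of 2-torsion instanton invariants*, J. Math. Sci. Univ. Tokyo 15 (2008), 257–289; arXiv:math/0701469.

[S2] H. Sasahira, *Floer homology for 2-torsion instanton invariants*, Asian J. Math. 17 (2013), 471–524.

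[S3] H. Sasahira, *Instanton Floer homology for lens spaces*, arXiv:1009.0331.

[W] C. T. C. Wall, *Diffeomorphisms of 4-manifolds* and *On simply-connected 4-manifolds*, J. London Math. Soc. 39 (1964), 131–140 and 141–149.
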